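\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rems}[equation]{Remarks}
\newtheorem{quest}[equation]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\oA}{\overline{\mathcal A}}
\newcommand{\J}{\mathcal J}
\newcommand{\Hy}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\oo}{\mathcal O}
\newcommand{\fH}{\mathfrak H}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
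\newcommand{\vi}{\textup{\textsf{(i)}}\ }
\newcommand{\vii}{\textup{\textsf{(ii)}}\ }
\newcommand{\viii}{\textup{\textsf{(iii)}}\ }
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title{Andreotti--Mayer loci via rank one degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_{g,k}$ be the locus of $g$-dimensional principally polarized abelian varieties whose theta divisor has a singular set of dimension at least $k$. Ciliberto and van der Geer conjectured that a component of $N_{g,k}$ with generic endomorphism ring $\Z$ has codimension at least $\binom{k+2}{2}$, with equality only for the Jacobian and the hyperelliptic loci. We prove this conjecture. We also obtain a bound that grows linearly with $g$ for each fixed $k\ge2$, and deduce that $N_{g,k}$ has codimension exactly $g-1$ for $3\le k\le g-2$. The main new tool is the existence of a rank one degeneration with Hodge generic abelian part in every Hodge generic family of dimension at least $3g-3$.
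\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Statement of the results}
We work over $\C$. A `subvariety' is always closed and irreducible, and a `very general' point is one outside a countable union of proper closed subsets. We write $\A_g$ for the moduli orbifold of principally polarized abelian varieties $(A,\Theta)$ of dimension $g$, and $\J_g$, resp. $\Hy_g$, for the closure in $\A_g$ of the locus of Jacobians, resp. of hyperelliptic Jacobians. The Andreotti--Mayer loci are the closed subsets
\[N_{g,k}=\{(A,\Theta)\in\A_g\mid \dim\Sing\Theta\ge k\}.\]
Given a subvariety $N\subset\A_g$, let $\End(N)$ be the endomorphism ring of its very general member. We call $N$ \emph{generic} if it contains a Hodge generic point, that is, a point with Mumford--Tate group $\mathrm{GSp}_{2g}$.

\begin{rems}
\vi A very general point of a generic subvariety $N$ is Hodge generic. In particular, one has $\End(N)=\Z$. The subvarieties $\J_g$ and $\Hy_g$ are generic.

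\vii By \cite{AM}, $\J_g$ is a component of $N_{g,g-4}$ and $\Hy_g$ is a component of $N_{g,g-3}$. Their codimensions are $\binom{g-2}2$ and $\binom{g-1}2$.

\viii The locus of products $\A_1\times\A_{g-1}$ has codimension $g-1$ and lies in $N_{g,g-2}$.\hfill$\lozenge$
\end{rems}

\begin{thm}\label{main}
Let $1\le k\le g-3$ and let $N$ be an irreducible component of $N_{g,k}$ with $\End(N)=\Z$. Then $\codim N\ge\binom{k+2}2$. Equality holds if and only if either $k=g-4$ and $N=\J_g$, or $k=g-3$ and $N=\Hy_g$.
\end{thm}

This statement is Conjecture 1.1 of Ciliberto and van der Geer \cite{CG2}; see also the survey \cite{GH}. It contains an answer to the Schottky problem: for $g\ge5$, the Jacobian locus is the only component of $N_{g,g-4}$ that has dimension at least $3g-3$ and generic endomorphism ring $\Z$.

Mumford \cite{Mu2} proved that $\codim N_{g,1}\ge2$, and the bounds of \cite{CG1} for general $k$ are linear in $k$. The case $k=1$ of the conjecture is the main result of \cite{CG2}. The case $k=g-3$ follows from the recent theorem of Meng--Popa \cite{MP} and Huang--Jiang \cite{HJ}, based on \cite{Ch}, that $\dim\Sing\Theta=g-3$ forces $(A,\Theta)$ to be a hyperelliptic Jacobian. We use these two results in the analysis of equality. The preprints \cite{MP,HJ} are needed only to identify $N$ when $k=g-3$.

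The conjectured bound does not depend on $g$. It turns out that a stronger one holds. Put
\[\gamma(g,k)=3+\sum_{i=2}^k\max\Big\{\,i+1,\ \Big\lceil\frac{g-k}2\Big\rceil\Big\}.\]
This number equals $\binom{k+2}2$ if $k=1$ or $g-k\le6$, and is larger otherwise.

\begin{thm}\label{growth}
Let $1\le k\le g-2$. Any subvariety $N\subset N_{g,k}$ with $\End(N)=\Z$ satisfies
\[\codim N\ \ge\ \gamma(g,k)\ \ge\ 3+\tfrac12(k-1)(g-k).\]
\end{thm}

\begin{cor}\label{exact}
For $3\le k\le g-2$, the locus $N_{g,k}$ has codimension exactly $g-1$ in $\A_g$.
\end{cor}

As in \cite{Mu2} and \cite{CG2}, we argue by degeneration. The difficulty is that the closure of $N$ might meet the boundary only in deep strata, or only over abelian varieties with extra endomorphisms. We show in \S\ref{s:chern} that this does not happen if $N$ is generic and $\dim N\ge3g-3$, which is exactly the range that matters.

\section{Generic subvarieties and symplectic geometry}
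Let $H=\C^{2g}$ be the standard symplectic space and $\cL$ its Lagrangian Grassmannian. The Siegel space $\fH_g$ is an open subset of $\cL$, the point $\tau$ being identified with $F_\tau=H^0(A_\tau,\Omega^1)\subset H$. One has $T^*_F\cL=\Sym^2F$, and we view tangent vectors at $F$ as symmetric forms on $F$. The Riemann theta function $\theta(\tau,z)$ and its $z$-derivatives satisfy the heat equation. For a solution $f$ of that equation, the covector $d_\tau f$ is a fixed nonzero multiple of the Hessian of $f$ in $z$.

Any nonconstant map from a smooth projective curve to a simple abelian variety induces a surjection from the Jacobian. This has the following standard consequences.

\begin{lem}\label{simple}
Let $A$ be a simple abelian variety and $V=T_0A$.

\vi A nonzero invariant $1$-form, resp. a non-torsion element of $\Pic^0A$, remains nontrivial on every projective curve that maps nonconstantly to $A$. A proper subvariety of $A$ has finite stabilizer under translations.

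\vii Let $X\subset A$ be a subvariety and $p:X\dashrightarrow\PP(V^*)$ a rational map such that $p(x)$ annihilates $T_xX$ for general $x$. Then $p$ is generically finite.\qed
\end{lem}

Next, we compare the condition $\End(N)=\Z$ with genericity.

\begin{lem}\label{endo}
Let $\tau$ be a very general point of a subvariety $N\subset\A_g$, and $F=F_\tau$.

\vi If $\End(N)\ne\Z$, there are $\phi\in\End F$ and $\epsilon=\pm1$ such that the bilinear map
\[\psi:F\times F\to\Sym^2F,\qquad \psi(v,v')=\phi(v)\,v'-\epsilon\, v\,\phi(v'),\]
is nonzero and its values are conormal to $N$. Moreover, $\codim N\ge g-1$.

\vii If $\End(N)=\Z$ and $\dim N>g$, then $N$ is generic.
\end{lem}
\begin{proof}
Choose a non-scalar $\phi\in\End(A_\tau)\otimes\Q$ on which the Rosati involution acts by a sign $\epsilon$. Since $\phi$ deforms along $N$, every $\xi\in T_\tau N$ satisfies $\xi(\phi v,v')=\epsilon\,\xi(v,\phi v')$. Thus the values of $\psi$ are conormal. If $\phi$ acts on $F$ by a scalar, then $\epsilon=-1$ and $\psi$ is a nonzero multiple of the product. Otherwise, take a vector $v$ that is not an eigenvector. By unique factorization, $\psi(v,v')=0$ implies $v'\in\C v$. In both cases the values of $\psi$ span a space of dimension at least $g-1$, proving (i).

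For (ii), we use the classification of irreducible Mumford--Tate representations with two Hodge weights, see \cite[\S4]{Pi}. The derived group of the generic Mumford--Tate group of $N$ acts irreducibly on $H$. Its simple factors over $\C$ are Galois conjugate, so $H$ is a tensor product of $n$ spaces of the same dimension $m$. The Hodge cocharacter is non-scalar on exactly one of them. If $n\ge2$, the associated domain embeds in a Grassmannian of $\C^m$, so it has dimension at most $m^2/4\le g/2$. If $n=1$ and the group is not $\Sp_{2g}$, then either $H=\wedge^l\C^{2l}$ with $l\geq3$ odd and the domain has dimension $2l-1$, or $H$ is a spin or half-spin representation of $\mathrm{Spin}_l$ with $l\ge11$ and the domain has dimension $l-2$. These dimensions are less than $g$.
\end{proof}

Given an isotropic subspace $W\subset H$ of dimension $j$, put $\cL_W=\{F\in\cL\mid F\supset W\}$. This is a smooth subvariety of codimension
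\[n_j=jg-\tbinom j2,\]
and its conormal space at $F$ is $W\cdot F\subset\Sym^2F$. The following result is a special case of the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT}. One uses that a weakly special subvariety through a Hodge generic point is either a point or all of $\A_g$.

\begin{thm}\label{AS}
Let $N\subset\A_g$ be a subvariety and $\wt N\subset\fH_g$ its preimage. An irreducible analytic component of $\wt N\cap\cL_W$ that contains a Hodge generic point has dimension at most $\max\{0,\dim N-n_j\}$.
\end{thm}

\begin{defn}
A subvariety $N$ has \emph{property} $(T_j)$ if, for some $j$-dimensional isotropic $W$, a smooth branch of $\wt N$ is transversal to $\cL_W$ at some point. In that case, $\wt N$ is transversal to $\cL_W$ at $\tau$ for general $\tau\in\wt N$ and general $W\subset F_\tau$.
\end{defn}

The first part of the next corollary is an application of Theorem \ref{AS} of the kind made in \cite{ACZ} and \cite{GMST}.

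\begin{cor}\label{trans}
\vi A generic subvariety of dimension at least $n_j$ has property $(T_j)$.

\vii If $g\ge2$, a subvariety with property $(T_2)$ is generic.
\end{cor}
\begin{proof}
Consider the manifold of pairs $(\tau,W)$, where $\tau$ lies in a smooth open piece of $\wt N$ and $W\subset F_\tau$ has dimension $j$. Its dimension is $\dim N+j(g-j)$. It maps to the Grassmannian of isotropic $j$-planes, which has dimension $n_j+j(g-j)$. Choose a point where this map has maximal rank and $\tau$ is Hodge generic. By Theorem \ref{AS}, the fiber through that point has dimension at most $\dim N-n_j$. So the map is a submersion there, which is the transversality required in (i).

Property $(T_2)$ implies $\dim N\ge2g-1>g$. If $\End(N)\neq\Z$, then for a general plane $W=\langle v,v'\rangle\subset F_\tau$ the nonzero element $\psi(v,v')\in W\cdot F_\tau$ is conormal both to $\wt N$ and to $\cL_W$. This is impossible, so (ii) follows from Lemma \ref{endo}(ii).
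\end{proof}

We now prove the inequality of Theorem \ref{main} for generic subvarieties. That the Hessians of $\theta$ at singular points are conormal to $N$ goes back to \cite{AM}; see \cite{CG2} for points of higher multiplicity. We study these covectors through the moment map of $T^*\cL$.

\begin{prop}\label{ineq}
A generic subvariety $N\subset N_{g,k}$, $k\ge1$, has codimension at least $\binom{k+2}2$.
\end{prop}
\begin{proof}
Put $d=\dim N$, and pass to a level cover over which $\Theta$ is globally defined. Increasing $k$ if necessary, choose a subvariety $\cS$ of the relative singular locus of $\Theta$ that dominates $N$ with general fibers of dimension $k$. Let $m\ge2$ be the multiplicity of the theta divisor at a general point of $\cS$. We work on a small smooth open piece of $\cS$, lifted to $\fH_g\times\C^g$.

Choose a $z$-derivative $f$ of $\theta$, of order $m-2$, whose Hessian $Q(\tau,z)\in\Sym^2F_\tau$ is nonzero on $\cS$. Both $f$ and $d_zf$ vanish on $\cS$. Differentiating $f=0$ shows that $Q$ is conormal to $N$. Differentiating $d_zf=0$ along a fiber $\cS_\tau$ shows that $Q$ annihilates $T_z\cS_\tau$. Hence the generic rank $j$ of $Q$ satisfies $1\le j\le g-k$.

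All derivatives of $\theta$ of order less than $m$ vanish on $\cS_\tau$, so $z\mapsto[Q(\tau,z)]$ is a rational map on $\cS_\tau$. For very general $\tau$ it is generically finite, by Lemma \ref{simple}(ii) applied to a nonzero row of $Q$. After shrinking, we conclude that
\[\Lambda=\{(\tau,\,s\,Q(\tau,z))\mid(\tau,z)\in\cS,\ s\in\C^*\}\subset T^*\cL\]
is a locally closed submanifold of dimension $d+k+1$. It lies in the conormal bundle of $\wt N$, so it is isotropic.

The moment map $\mu:T^*\cL\to\mathfrak{sp}(H)^*=\Sym^2H$ is induced by the inclusions $\Sym^2F\subset\Sym^2H$. The covectors of rank $j$ form a single $\Sp(H)$-orbit $\mathcal C\subset T^*\cL$. Its image is the coadjoint orbit $O$ of tensors of rank $j$ with isotropic image, and
\[\dim O=n_j+j(g-j)+\tbinom{j+1}2=2n_j.\]
As for any orbit of a Hamiltonian action, the restriction of the symplectic form to $\mathcal C$ is the pullback of the symplectic form of $O$. Since $\Lambda\subset\mathcal C$ is isotropic, $\mu|_\Lambda$ has rank at most $n_j$. Therefore its fibers have dimension at least $d+k+1-n_j$.

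The fiber over $Q\in O$ projects injectively to $\wt N\cap\cL_W$, where $W$ is the image of $Q$. Applying Theorem \ref{AS} to a fiber through a Hodge generic point, we get $d+k+1-n_j\le\max\{0,d-n_j\}$. This forces
\[d+k+1\le n_j\le n_{g-k}=\dim\A_g-\tbinom{k+1}2,\]
which is the required inequality.
\end{proof}

\section{Chern classes and degenerations}\label{s:chern}
Put $h=g-1$. Recall from \cite{Mu2} the partial compactification of $\A_g$ by degenerations of torus rank one. Its boundary is the universal family over $\A_h$. Thus a boundary point is a triple $(B,\Xi,b)$ with $(B,\Xi)\in\A_h$ and $b\in B$, up to isomorphism.

\begin{defn}
A \emph{boundary divisor} of a subvariety $N\subset\A_g$ is an irreducible component $Z$ of the intersection of this boundary with the closure of $N$. It has dimension $\dim N-1$. The \emph{base} of $Z$ is its image in $\A_h$.
\end{defn}

The theorem below is the main step of the paper.

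\begin{thm}\label{boundary}
Let $g\ge3$. A generic subvariety $N\subset\A_g$ of dimension at least $3g-3$ has a boundary divisor whose base is generic.
\end{thm}

For the proof, we fix a level $n\ge3$ and a smooth projective toroidal compactification $\oA_g$, at that level, with normal crossing boundary. Let $\la_i$ be the Chern classes of the Hodge bundle of the semi-abelian scheme on $\oA_g$. We will use the following known facts.

\begin{lem}\label{lambda}
\vi The class $\la_g$ vanishes in the rational Chow ring of the interior of $\oA_g$.

\vii Let $R\subset\oA_g$ be a subvariety of generic torus rank $\nu$. There are a smooth projective variety $\wt R$, generically finite over $R$, and a morphism $\wt R\to\oA_{g-\nu}$ that classifies the abelian part, such that the two pullbacks of each $\la_i$ to $\wt R$ agree. In particular, $\la_i$ vanishes on $\wt R$ for $i>g-\nu$.
\end{lem}

Part (i) is due to van der Geer \cite[Proposition 1.2]{Ge}. In part (ii), choose $\wt R$ so that the generic torus splits and the classifying map extends. By \cite[I.2.7, I.2.9]{FC}, the semi-abelian scheme over $\wt R$ is then an extension, by $\mathbb G_m^\nu$, of the one pulled back from $\oA_{g-\nu}$. The resulting vanishing is also proved in \cite{CMOP}.

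\begin{lem}\label{positive}
Let $X$ be a smooth projective variety and $f:X\to\oA_g$ a morphism whose image meets the interior. Let $N\subset\A_g$ be the corresponding subvariety. Let $\eta$ be the pullback of an ample class under a generically finite morphism from $X$, and assume $\dim X\ge n_j$. Then
\[\int_Xf^*(\la_g\la_{g-1}\cdots\la_{g-j+1})\cdot\eta^{\dim X-n_j}\]
is nonzero if and only if $N$ has property $(T_j)$.
\end{lem}
\begin{proof}
After blowing up, the preimage of the boundary is a normal crossing divisor. The Hodge metric is good in the sense of Mumford, and so is its pullback to $X$. By \cite[Theorems 1.4 and 3.1]{Mu1}, the number in question is the integral, over the interior, of the corresponding product of Chern forms with a power of a smooth form representing $\eta$. We take the latter form to be semipositive, and positive on a dense open set.

Let us compute $c_g\wedge\dots\wedge c_{g-j+1}$ at a point $F\in\fH_g$. By Hirzebruch proportionality, it equals the value at $F$ of the same product of Chern forms for the dual $\mathcal F^*$ of the tautological bundle on $\cL$. These forms are invariant under a compact form $K$ of $\Sp(H)$.

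A nonzero $v\in H$ defines a section of $\mathcal F^*$ with zero scheme $\cL_{\C v}$. On that scheme, $\mathcal F$ is an extension of the tautological bundle of rank $g-1$ by a trivial line bundle. Iterating, we find that $c_g(\mathcal F^*)\cdots c_{g-j+1}(\mathcal F^*)$ is the class of $\cL_W$, where $\dim W=j$. The average of the currents $[\cL_W]$ over $K$ is an invariant form in the same class, and an invariant form on a compact symmetric space is determined by its class. We deduce that
\[(c_g\wedge\dots\wedge c_{g-j+1})_F=\mathrm{const}\cdot\int_{W\subset F}\mathrm{vol}_W\,dW,\qquad\mathrm{const}>0,\]
where $\mathrm{vol}_W$ is the pullback to $T_F\cL$ of the volume form of $T_F\cL/T_F\cL_W$.

Hence our integrand is nonnegative. At a general point $x\in X$, it is positive if and only if $T_xX\to T_F\cL/T_F\cL_W$ is surjective for some $W\subset F$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
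Let $\overline N\subset\oA_g$ be the closure of a component of the preimage of $N$, let $\eta$ be an ample class on it, and put $d=\dim N$. Note that $n_3=3g-3$. By Corollary \ref{trans}(i) and Lemma \ref{positive}, one has
\[\int_{\overline N}\la_g\la_{g-1}\la_{g-2}\,\eta^{d-3g+3}\ne0.\]
By Lemma \ref{lambda}(i) and the localization sequence for Chow groups, $\la_g\cap[\overline N]$ is represented by a rational cycle supported on the boundary of $\overline N$. So there is a subvariety $R$ of that boundary, of dimension $d-g$, such that
\[\int_R\la_{g-1}\la_{g-2}\,\eta^{d-3g+3}\ne0.\]

By Lemma \ref{lambda}(ii), the generic torus rank of $R$ is one, and $\la_{g-1}\la_{g-2}$ is pulled back from the class $\la_h\la_{h-1}$ on $\oA_h$. Applying Lemma \ref{positive} to $\wt R\to\oA_h$, we see that the image of $R$ in $\A_h$ has property $(T_2)$. It is therefore generic, by Corollary \ref{trans}(ii). Any irreducible component of the boundary of $\overline N$ that contains $R$ has generic torus rank one, and gives the required boundary divisor.
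\end{proof}

\section{The case of theta divisors}
We recall the shape of $\theta$ near the boundary, cf. \cite{Mu2}, \cite{CG2}. Write
\[\tau=\begin{pmatrix}\tau_{11}&b^{\mathsf T}\\ b&\tau'\end{pmatrix},\qquad z=(z_1,x),\qquad t=e^{2\pi i\tau_{11}},\qquad w=e^{2\pi i(z_1+\tau_{11}/2)}.\]
Then $m=(t,b,\tau')$ is a system of local coordinates on the partial compactification, in which the boundary is $\{t=0\}$. Put $y=(w,x)\in\C^*\times\C^h$ and abbreviate $\theta(x)=\theta(\tau',x)$. The theta function becomes
\begin{equation}\label{FJ}
\vartheta(m,y)=\sum_{n\in\Z}t^{n(n-1)/2}w^n\,\theta(x+nb)=\theta(x)+w\,\theta(x+b)+O(t).
\end{equation}

Fix a boundary point $m_0=(0,b,\tau')$, and let $(B,\Xi)$ correspond to $\tau'$. The period lattice of $B$ acts on $\C^*\times\C^h$. The quotient is the complement of the zero section in the line bundle $P_b=\oo(\Xi)\otimes\oo(\Xi-b)^{-1}$, with fiber coordinate $w$. The singular locus of $\vartheta(m_0,\cdot)=0$ descends to the algebraic subset
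\begin{equation}\label{Sb}
S_b=\{(w,x)\mid w\ne0,\quad\theta(x)=\theta(x+b)=0,\quad d\theta(x)+w\,d\theta(x+b)=0\}.
\end{equation}

Now let $N\subset N_{g,k}$ be generic of dimension $d$, with $k\ge1$. Suppose that $m_0$ lies in the closure of $N$, and let $\wt N$ be an irreducible local branch of that closure at $m_0$. In $\wt N\times\C^*\times\C^h$, consider the set $\vartheta=d_y\vartheta=0$, and its closed analytic subset where the fiber over $\wt N$ has local dimension at least $k$. Let $\cS$ be the union of those components of the latter that dominate $\wt N$. It is stable under the period lattice. Its components have dimension at least $d+k$, so its fibers have dimension at least $k$ at each of their points.

\begin{lem}\label{limit}
The fiber of $\cS$ over $m_0$ is nonempty. In particular, $\dim S_b\ge k$. Furthermore, $\dim\Sing\Xi\ge k-1$.
\end{lem}
\begin{proof}
Let $\tau$ correspond to a very general point of $\wt N$, and let $\Sigma\subset A_\tau$ be a component of $\Sing\Theta$ of dimension at least $k$. Write $z=\alpha+\tau\beta$ with $\alpha,\beta\in\R^g$. The map $\beta_1:\Sigma\to\R/\Z$ is surjective. Otherwise it would lift to a pluriharmonic function, hence be constant, and the $(1,0)$-part of $d\beta_1$ would vanish on $\Sigma$, contrary to Lemma \ref{simple}(i).

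Choose a point of $\Sigma$ with $\beta_1=-\frac12$ and with all the other coordinates $\alpha_i,\beta_i$ in $[0,1]$. Writing $\alpha=(\alpha_1,\alpha')$ and $\beta=(\beta_1,\beta')$, we have
\[z_1+\tau_{11}/2=\alpha_1+b\cdot\beta',\qquad x=\alpha'-b/2+\tau'\beta'.\]
So $y$ stays in a compact subset of $\C^*\times\C^h$ as we approach $m_0$. This gives a point of $\cS$ over $m_0$.

If we choose $\beta_1=0$ instead, then $z$ itself stays bounded. In the variables $(z_1,x)$, the theta function is holomorphic in $t^{1/2}$ and equals $\theta(x)$ at $t=0$. By semicontinuity of fiber dimension, $\C\times\Sing\Xi$ has dimension at least $k$.
\end{proof}

In the next two lemmas, $(B,\Xi)$ is a fixed \emph{simple} principally polarized abelian variety. We put $V=T_0B$ and $\sigma=\dim\Sing\Xi$.

\begin{lem}\label{zero}
Let $b\in B$ be non-torsion, and let $X\subset S_b$ be a subvariety of dimension at least $2$. The closure of $X$ in $P_b$ meets the zero section in a nonempty set of pure dimension $\dim X-1$, contained in $\Sing\Xi\cap(\Xi-b)$.
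\end{lem}
\begin{proof}
The containment follows by putting $w=0$ in \eqref{Sb}. Suppose that the intersection is empty. In the closure of $X$ in the $\PP^1$-bundle that compactifies $P_b$, choose a projective curve that meets $X$ and is not contracted in $B$. On this curve, $1/w$ is a nonzero regular section of the degree zero line bundle $P_b^{-1}$. So $P_b$ is trivial on it, contrary to Lemma \ref{simple}(i).
\end{proof}

The following lemma extends to several translates an argument of Mumford \cite{Mu2} about two tangent translates of $\Xi$. Results in the same spirit, for multisecants of the Kummer variety, are due to Debarre \cite{De}.

\begin{lem}\label{sum}
Assume $\sigma\ge0$. Let $\Sigma,Y\subset B$ be subvarieties such that $\dim\Sigma>0$ and $\Sigma+Y\subset\Xi$. Then $\dim Y\le\sigma+\codim Y$.
\end{lem}
\begin{proof}
Put $e=\codim Y$, and choose $z_0,\dots,z_e\in\Sigma$ with non-torsion pairwise differences. Let $L_i=\oo(\Xi-z_i)|_Y$. Since $\theta(z_i+b)$ vanishes for $b\in Y$, the differential $d\theta(z_i+b)$ is a section of $V^*\otimes L_i$, and it is conormal to $Y$. So these $e+1$ covectors are linearly dependent.

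Let $\PP\to Y$ be the bundle of lines in $\bigoplus_iL_i^{-1}$, with homogeneous coordinates $a_i\in H^0(\PP,\oo(1)\otimes L_i^{-1})$. The closed set $I\subset\PP$ defined by $\sum a_i\,d\theta(z_i+b)=0$ maps onto $Y$. It therefore suffices to prove the following claim: if at most $m$ of the $a_i$ are not identically zero on a subvariety $J\subset I$, then $\dim J\le\sigma+m-1$.

If only $a_i$ is not identically zero, then $J$ embeds in $\Sing\Xi-z_i$, and the claim holds. Assume that at least two coordinates are not identically zero, and that $\dim J>0$. If none of these coordinates had a zero on $J$, then $J$ would be finite over $Y$, and some $L_i\otimes L_j^{-1}$, $i\ne j$, would be trivial on $J$. This contradicts Lemma \ref{simple}(i). So one of them cuts out a nonempty divisor on $J$, and the claim follows by induction on $m$.
\end{proof}

Let $N\subset N_{g,k}$ be generic, and let $Z$ be a boundary divisor of $N$ with generic base $M$. Take a very general $(B,\Xi)\in M$ and put $\sigma=\dim\Sing\Xi$, so that $M\subset N_{h,\sigma}$. Let $Y\subset B$ be a component of the fiber of $Z$, and let $e$ be its codimension in $B$. Counting dimensions gives
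\begin{equation}\label{count}
\codim N=\codim M+e.
\end{equation}

\begin{prop}\label{step}
Assume that $k\ge2$ and $r:=g-k\ge3$. Then $\sigma\ge k-1$, and one has:

\vi Either $e\ge k$, or $\sigma\ge k-1+r/2$.

\vii If $\sigma=k-1$, then $e\ge\max\{k+1,\,r/2\}$. If moreover $\dim Y>0$, then $\Sigma+Y\subset\Xi$ for some $(k-1)$-dimensional component $\Sigma$ of $\Sing\Xi$.
\end{prop}
\begin{proof}
Lemma \ref{limit} gives $\sigma\ge k-1$. If $Y$ is a point, then $e=h=k+r-1$ and there is nothing more to prove. So assume $\dim Y>0$. By Lemma \ref{limit}, the family $\{S_b\}_{b\in Y}$ contains a subvariety $X$ that dominates $Y$ with general fibers $X_b$ of dimension at least $k$. We distinguish two cases.

Suppose first that $p=d\theta(x+b)$ is not identically zero on $X$. Then $w$ is determined by $(b,x)$ at a general point, so each component of $X_b$ is birational to its image in $B$. For a tangent vector to $X$, equations \eqref{Sb} give $p(\delta x)=0$ and $p(\delta x+\delta b)=0$. Thus $p$ annihilates both $T_bY$ and the tangent space of the image of $X_b$. By Lemma \ref{simple}(ii), $p$ maps $X_b$ generically finitely to the projectivized conormal space of $Y$ at $b$, which is $\PP^{e-1}$. Hence $e\ge k+1$.

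Suppose next that $d\theta(x+b)=0$ on $X$, so that $d\theta(x)=0$ as well. Let $X'\subset Y\times B$ be the closure of the image of $X$. Its general fibers $X'_b$ have dimension at least $k-1$. Let $\Sigma_1,\Sigma_2\subset\Sing\Xi$ be the images of $X'$ under the maps $x$ and $x+b$. At a general point of $X'$, put $T_1=T_x\Sigma_1$ and $T_2=T_{x+b}\Sigma_2$.

If $T_1+T_2=V$, then $k-1\le\dim(T_1\cap T_2)\le2\sigma-h$, that is, $\sigma\ge k-1+r/2$. If not, there is a nonzero rational map $p:X'\dashrightarrow V^*$ that annihilates $T_1+T_2$. It annihilates $T_bY$ and $T_xX'_b$, so Lemma \ref{simple}(ii) gives $e\ge k$ as before. This proves (i).

Now let $\sigma=k-1$. In the second case, translation by a general $b\in Y$ would carry a $(k-1)$-dimensional component of $\Sing\Xi$ onto such a component. Only finitely many $b$ can do this, by Lemma \ref{simple}(i). So we are in the first case, and $e\ge k+1$. By Lemma \ref{zero}, for every non-torsion $b\in Y$ the divisor $\Xi-b$ contains a $(k-1)$-dimensional component of $\Sing\Xi$. There are finitely many of these, so one of them satisfies $\Sigma+Y\subset\Xi$. Since $k\ge2$, Lemma \ref{sum} applies and gives $h-e\le k-1+e$. This means that $e\ge r/2$.
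\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Put $r=g-k$. A termwise comparison with $1+2+\dots+(s+1)$ shows that
\begin{equation}\label{compare}
\gamma(g,k)\le\tbinom{s+2}2\qquad\text{for every integer } s\ge\max\{k,\ k+r/2-3\}.
\end{equation}
If $N$ is not generic, Lemma \ref{endo}(ii) gives $\codim N\ge\binom g2$, which suffices by \eqref{compare} with $s=g-2$. For generic $N$, we use induction on $g$. If $k=1$ or $r\le6$, the result is Proposition \ref{ineq}.

Let $k\ge2$ and $r\ge7$. By \eqref{compare} with $s=g-4$, we may assume that $\codim N\le\binom{g-2}2$, that is, $\dim N\ge3g-3$. Theorem \ref{boundary} provides a boundary divisor with generic base $M$. We apply \eqref{count} and Proposition \ref{step}.

If $\sigma=k-1$, the induction hypothesis gives
\[\codim N\ge\gamma(g-1,k-1)+\max\{k+1,\lceil r/2\rceil\}=\gamma(g,k).\]
If $\sigma\ge k$ and $e\ge k$, it gives $\codim N\ge\gamma(g-1,k)+k$. This exceeds $\gamma(g,k)$, since each of the $k-1$ terms in the sum defining $\gamma$ drops by at most one. In the remaining case $\sigma\ge k-1+r/2$, and Proposition \ref{ineq} together with \eqref{compare} gives $\codim M\ge\binom{\sigma+2}2\ge\gamma(g,k)$.
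\end{proof}

To deduce Corollary \ref{exact}, let $N$ be a component of $N_{g,k}\subset N_{g,3}$. If $\End(N)=\Z$, then $\codim N\ge\gamma(g,3)\ge g$. Otherwise $\codim N\ge g-1$, by Lemma \ref{endo}(i). The value $g-1$ is attained by $\A_1\times\A_{g-1}$.

\section{The case of equality}
We need some classical facts. Let $(B,\Xi)$ be the Jacobian of a general curve $C$ of genus $h\ge5$, and put $\Sigma=\Sing\Xi$.

\begin{thm}\label{jac}
\vi The variety $\Sigma$ is irreducible of dimension $h-4$. The Hessian $Q_z$ of $\theta$ at a general point $z\in\Sigma$ has rank $4$, and these Hessians span a space of dimension $\binom{h-2}2$.

\vii The set of $b\in B$ such that $\Sigma+b\subset\Xi$ is the surface $C-C$.
\end{thm}

Part (i) combines the theorem of \cite{AM} with the irreducibility of $W^1_{h-1}$, see \cite[Chapters V and VI]{ACGH}. Part (ii) is due to Welters \cite{We}.

Let $Z_0$ be the closure, in the universal family over $\A_h$, of the union of the surfaces $C-C$. The next proposition is a version at the boundary of the tangent space computation of \cite{AM}.

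\begin{prop}\label{unique}
Let $g\ge6$. There is at most one generic subvariety $N\subset N_{g,g-4}$ of dimension $3g-3$ that has $Z_0$ as a boundary divisor.
\end{prop}
\begin{proof}
Put $k=g-4$ and fix a very general point $m_0=(0,b,\tau')$ of $Z_0$. Thus $B$ is simple, $b$ is non-torsion and $\dim\Sigma=k-1$. Choose a $4$-dimensional subspace $\Pi\subset\C^h$ on which $Q_z$ is nondegenerate for general $z\in\Sigma$.

Let $X$ be a component of $S_b$ of dimension at least $k$. By Lemma \ref{zero}, $X$ has dimension $k$ and its closure meets the zero section exactly in $\Sigma$. Near the point $(0,z)$, for general $z\in\Sigma$, the four equations
\[\partial_v\theta(x)+w\,\partial_v\theta(x+b)=0,\qquad v\in\Pi,\]
define a smooth germ of dimension $h+1-4=k$. This germ must be the germ of the closure of $X$. It follows that $X$ is unique, and that the Hessian of $\vartheta(m_0,\cdot)$ along $\Pi$ is nondegenerate on a dense open subset of $X$. Let $X^\circ\subset\C^*\times\C^h$ be the preimage of this subset.

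The covector $d\theta(x+b)$ is not identically zero on $X$. Indeed, otherwise we would have $\Sigma+b=\Sigma$, and $b$ would be torsion. As in the proof of Proposition \ref{step}, it defines a generically finite map $X\dashrightarrow\PP(V^*)$. So its values span a space of dimension at least $k+1=h-2$.

For $y\in X^\circ$ and $m$ close to $m_0$, the restriction of $\vartheta(m,\cdot)$ to $y+\Pi$ has a unique critical point $y(m)$ close to $y$. Put $\varphi_y(m)=\vartheta(m,y(m))$. These holomorphic germs vanish at $m_0$ and do not depend on $N$.

We claim that each $\varphi_y$ vanishes on every branch $\wt N$ at $m_0$ of the closure of $N$. Let $\cS$ be as in Lemma \ref{limit}. Its fiber over $m_0$ is nonempty, is stable under the lattice, and has dimension at least $k$ at each point. So this fiber is the full preimage of $X$, and $(m_0,y)\in\cS$. The slice $y+\Pi$ has codimension $k$ in $\C^*\times\C^h$. Hence the germ of $\cS\cap(\wt N\times(y+\Pi))$ at $(m_0,y)$ has dimension at least $\dim N$. It lies in the graph of $m\mapsto y(m)$, so it projects onto the irreducible germ $\wt N$. The claim follows, since $\vartheta=0$ on $\cS$.

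It remains to bound the common kernel of the differentials $d\varphi_y$ at $m_0$. Since $y$ is a critical point, \eqref{FJ} shows that the value of $d\varphi_y$ on a vector $(0,\delta b,\delta\tau')$ is
\[\partial_{\delta\tau'}\theta(x)+w\,\partial_{\delta\tau'}\theta(x+b)+w\,d\theta(x+b)(\delta b).\]
Suppose that this vanishes for all $y\in X^\circ$. Letting $y$ tend to $(0,z)$ and using the heat equation, we find that $\delta\tau'$ is annihilated by all the $Q_z$. By Theorem \ref{jac}(i), this confines $\delta\tau'$ to a space of dimension $3h-3$. If $\delta\tau'=0$, then $\delta b$ is annihilated by all the covectors $d\theta(x+b)$, so it lies in a space of dimension at most $2$. Allowing one more dimension for the variable $t$, we see that the common kernel has dimension at most $3h=3g-3$.

Thus finitely many of the $\varphi_y$ cut out a smooth germ of dimension $3g-3$, independent of $N$, which contains $\wt N$. This germ equals $\wt N$, and so it determines $N$.
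\end{proof}

\begin{thm}\label{equality}
Let $1\le k\le g-4$, and let $N\subset N_{g,k}$ be a generic subvariety of codimension $\binom{k+2}2$. Then $k=g-4$ and $N=\J_g$.
\end{thm}
\begin{proof}
We use induction on $k$. If $k=1$, then $N$ is a component of $N_{g,1}$ by Proposition \ref{ineq}, and the statement is the case $k=1$ of Theorem \ref{main}, proved in \cite{CG2}.

Let $k\ge2$. Since $k\le g-4$, we have $\dim N\ge3g-3$. Theorem \ref{boundary} provides a boundary divisor $Z$ with generic base $M$, and we use the notation of Proposition \ref{step}. By \eqref{count} and Proposition \ref{ineq},
\[\tbinom{k+2}2=\codim M+e\ge\tbinom{\sigma+2}2+e.\]
If $\sigma\ge k$, this forces $\sigma=k$ and $e=0$, contrary to Proposition \ref{step}(i). So $\sigma=k-1$. Then $e\ge k+1$ by Proposition \ref{step}(ii), and we conclude that $e=k+1$ and $\codim M=\binom{k+1}2$.

The induction hypothesis, applied to $M\subset N_{h,k-1}$, yields $k=g-4$ and $M=\J_h$. In particular, $\dim Y=h-k-1=2$. By Proposition \ref{step}(ii) and Theorem \ref{jac}, we get $Y=C-C$. Hence $Z=Z_0$.

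The same reasoning applies to $\J_g$ in place of $N$, so $Z_0$ is a boundary divisor of $\J_g$ as well. Proposition \ref{unique} now gives $N=\J_g$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. The inequality is contained in Theorem \ref{growth}, and it is an equality for $\J_g$ and $\Hy_g$. Conversely, assume that $\codim N=\binom{k+2}2$. Then $\dim N\ge2g-1$, so $N$ is generic by Lemma \ref{endo}(ii). If $k\le g-4$, Theorem \ref{equality} applies. If $k=g-3$, a very general member of $N$ is simple, so its theta divisor is normal by \cite{EL} and $\dim\Sing\Theta=g-3$. It is a hyperelliptic Jacobian by \cite{MP} or \cite{HJ}. Thus $N\subset\Hy_g$, and the two have the same dimension.\qed

\section{Additional comments and questions}
\subsection{Relation to compact subvarieties}
Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} proved that a generic subvariety of $\A_g$ of dimension at least $g$ is not compact. Theorem \ref{boundary} may be viewed as a refinement of their result in higher dimension. There is also an intermediate statement. Running the proof of Theorem \ref{boundary} with $\la_g\la_{g-1}$ in place of $\la_g\la_{g-1}\la_{g-2}$, one finds that every generic subvariety of dimension at least $2g-1$ has a boundary divisor of torus rank one. The three thresholds $g$, $2g-1$ and $3g-3$ are the numbers $n_1$, $n_2$ and $n_3$.

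\subsection{Curves in the singular locus}
Lemma \ref{sum} requires $\Sigma$ to have positive dimension. For this reason, Theorem \ref{growth} gives nothing beyond the bound $3$ when $k=1$. Together with Lemma \ref{endo}(i), it shows that $g/2+2\le\codim N_{g,2}\le g-1$ for $g\ge6$. We do not determine the codimensions of $N_{g,1}$ and $N_{g,2}$.

\begin{quest}
Is it true that $\codim N_{g,1}=g-1$ for all sufficiently large $g$?
\end{quest}

\end{document}
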